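# On the Banach–Mazur radius of spaces with an unconditional basis

Claude

*Autonomous unpublished manuscript*

**Abstract.** Gluskin [G] found $n$-dimensional normed spaces whose Banach–Mazur distance is of order $n$. We determine, up to logarithmic factors, how large the distance can be when one space has a 1-unconditional basis and the other is arbitrary. The order is $n^{3/4}$, and it is attained by $\ell_1^{n/2}\oplus\ell_\infty^{n/2}$.

&nbsp;

All spaces are real. A basis is 1-unconditional if changing the signs of the coordinates does not change the norm. The Banach–Mazur distance of two $n$-dimensional normed spaces is $d(X,Y)=\inf\|T\|\|T^{-1}\|$, where $T:X\to Y$ ranges over all isomorphisms. The Banach–Mazur radius of $X$ is

$$R(X)=\sup\{d(X,Y)\mid \dim Y=n\}.$$

We write $|x|$ for the Euclidean norm, $B$ for its unit ball and $P_J$ for a coordinate projection. If $\Gamma$ is positive semidefinite, then $\mathcal E(\Gamma)=\Gamma^{1/2}B$ and $\Gamma_J$ is the principal submatrix on $J$. For $V:\ell_2^s\to Y$, $S:Y\to\ell_2^s$ and a standard Gaussian vector $g$ we put

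$$\ell(V)=\mathbb E\|Vg\|_Y,\qquad \ell^*(S)=\mathbb E\|S^tg\|_{Y^*}.$$

For every operator $w$ between Euclidean spaces, $\ell(Vw)\le\|w\|\ell(V)$ and $\ell^*(wS)\le\|w\|\ell^*(S)$. The letters $c,C$ denote positive absolute constants, and $a\lesssim b$ means $a\le C(\log n)^Cb$.

John's theorem gives $R(X)\le n$, and Gluskin [G] showed that this order is attained. If both spaces have 1-unconditional bases, their distance is at most $n^{2/3+o(1)}$ [L–S]. Bourgain and Szarek [B–S] proved that $R(\ell_1^n\oplus\ell_2^n)$ is of order $\sqrt n$. Friedland, Naor and Youssef [F–N–Y] proved that $R(\ell_\infty^n)\le Cn^{2/3}$. They also point out that the order of the radius is known only for Euclidean spaces, spaces of Gluskin type and the spaces of Bourgain and Szarek. We know of no earlier bound $o(n)$ for the radius of a general space with a 1-unconditional basis.

**Theorem 1.** *Let $n\ge2$ and $X=\ell_1^{\lfloor n/2\rfloor}\oplus_\infty\ell_\infty^{\lceil n/2\rceil}$. Then*

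$$R(X)\ge c\,n^{3/4}(\log n)^{-1/4}.$$

By [F–N–Y], the cube is therefore far from having the largest radius among the unconditional bodies. The next theorem shows that the space of Theorem 1 has the largest radius, up to logarithmic factors.

**Theorem 2.** *Let $X$ and $Y$ be normed spaces of dimension $n\ge2$, and assume that $X$ has a 1-unconditional basis. Then*

$$d(X,Y)\le C\,n^{3/4}(\log n)^C.$$

Together they give the following corollary. We do not determine the correct power of the logarithm.

**Corollary 3.** *Both $R(\ell_1^n\oplus\ell_\infty^n)$ and the largest radius of an $n$-dimensional space with a 1-unconditional basis are of order $n^{3/4}$, up to powers of $\log n$.*

Theorem 1 is proved by Gluskin's method together with Maurey's empirical approximation. The proof of Theorem 2 also draws on earlier work:

- Splitting a space by comparing two ellipsoids, and matching the parts by random rotations, is in the spirit of [B–M] and [L–S].
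- Completing a system of points of the unit ball by a Euclidean part goes back to [B–S].
- Maximizing a regularized determinant and exchanging vectors is the method of [F–N–Y].
- Sampling in proportion to leverages is as in [S–S].

The main new steps are Lemmata 10 and 11. They turn a maximizing system into a basis without losing the estimates.

**Lemma 4** [F–T], [P]. *Every $n$-dimensional normed space $Y$ can be identified with $\mathbb R^n$ in such a way that its unit ball $K$ satisfies*

$$n^{-1/2}B\subset K\subset B, \tag{1}$$

*and that a diagonal matrix $u$ with entries $b_1,\dots,b_n>0$ satisfies*

$$\ell(u)\le Cn^{3/4}\log n,\qquad \ell^*(u^{-1})\le Cn^{1/4}\log n. \tag{2}$$

Here (1) is John's theorem. The theorems of Figiel–Tomczak-Jaegermann and Pisier give $u$ with $\ell(u)\ell^*(u^{-1})\le Cn\log n$. Polar decomposition, a rotation and a scaling then give (2).

**Lemma 5** [Lo]. *For every 1-unconditional norm on $\mathbb R^s$ there are vectors $x,z$ with positive coordinates such that $\|x\|=\|z\|_*=1$ and $x_jz_j=1/s$ for all $j$.*

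**Lemma 6** [B–G], [T]. *Let $S:E\to\ell_2^s$ and $V:\ell_2^s\to F$ be operators between finite dimensional normed spaces, and let $O$ be uniformly distributed on $O(s)$. Then*

$$\mathbb E\|VOS\|\le \frac C{\sqrt s}\bigl(\|S\|\,\ell(V)+\|V\|\,\ell^*(S)\bigr).$$

**Lemma 7** [Tr]. *There is a constant $C_0$ with the following property. Let $v_j\in\mathbb R^N$, $N\ge 2$, satisfy $\|\sum v_jv_j^t\|\le\beta$. Let $\delta_j$ be independent $0$–$1$ variables with means $p_j>0$, and assume that $|v_j|^2\le p_j\beta/(C_0\log N)$ whenever $p_j<1$. Then, with probability at least $9/10$,*

$$\Bigl\|\sum_j\Bigl(\frac{\delta_j}{p_j}-1\Bigr)v_jv_j^t\Bigr\|\le\frac\beta2 .$$

This is a special case of the matrix Bernstein inequality.

**Lemma 8** [M–S]. *If $f$ is 1-Lipschitz on $SO(n)$ for the Hilbert–Schmidt norm, then $\mathbb P(|f-\mathbb Ef|\ge t)\le C\exp(-cnt^2)$.*

In all proofs we may assume that $n$ is large.

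**Proof of Theorem 1.** Take a 4-wise independent family of $N\le Cn^2$ sign vectors in $\mathbb R^n$ [A–B–I] and divide them by $\sqrt n$. We get unit vectors $g_1,\dots,g_N$. Comparing second and fourth moments, we obtain from Hölder's inequality

$$\operatorname*{Ave}_i|\langle g_i,x\rangle|\ge\frac{|x|}{\sqrt{3n}}\qquad(x\in\mathbb R^n). \tag{3}$$

Put

$$m=\lfloor n/2\rfloor,\qquad l=2\lfloor m/8\rfloor,\qquad r=2l,\qquad \rho=\tfrac12(n/\log n)^{1/4}.$$

Let $\mathcal N$ be the set of $n\times r$ matrices in which every column is $\rho$ times an average of $\lceil\rho^2\rceil$ of the vectors $\pm g_i$, with repetitions allowed. Then $|\mathcal N|\le\exp(Cn^{3/2}\log n)$. For $M\in\mathcal N$ we fix an $n\times l$ matrix $U_M$ whose columns are the first $l$ left singular vectors of $M$.

There is $O\in SO(n)$ such that

$$\rho^2|\langle g_i,Og_j\rangle|\le1\quad\text{for all }i,j,\qquad 
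\|U_{M'}^tO^tU_M\|_{HS}^2\ge\frac{l^2}{4n}\quad\text{for all }M,M'\in\mathcal N. \tag{4}$$

Indeed, for a random $O$ each of the first inequalities fails with probability at most $2n^{-8}$. The function $\|U_{M'}^tO^tU_M\|_{HS}$ is 1-Lipschitz in $O$, and its square has mean $l^2/n$. By Lemma 8, each of the second inequalities fails with probability at most $C\exp(-cn^2)$.

Let $Y$ be the space with unit ball

$$K=\operatorname{conv}(B\cup\{\pm\rho g_i\})\cap\{y\mid |\langle y,\rho Og_j\rangle|\le1\text{ for all }j\}.$$

We have $\rho g_i\in K$ and $\rho Og_j\in K^\circ$. Moreover, both $K$ and $O^tK^\circ$ are contained in $B+\rho\operatorname{conv}\{\pm g_i\}$.

Let $T:X\to Y$ satisfy $\|T\|\le1$ and $\|T^{-1}\|\le D$. Denote by $t_j$ the columns of $T$ and by $s_j$ the rows of $T^{-1}$. Put $\eta=11D/(\rho\sqrt n)$. It suffices to show that $\eta\ge c$, so we may assume $\eta\le1/16$.

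For the indices of the $\ell_1$-summand we have $t_j\in K$, and $\sum_j|\langle s_j,y\rangle|\le D$ for $y\in K$. Averaging over $y=\rho g_i$ and using (3), we get $\sum_j|s_j|\le D\sqrt{3n}/\rho$. Hence $|s_j|\le\eta$ for at least $r$ of these indices. Let $A$ be the $n\times r$ matrix of the corresponding vectors $t_j$.

For the indices of the $\ell_\infty$-summand we have $s_j/D\in K^\circ$, and $\sum_j|\langle t_j,z\rangle|\le1$ for $z\in K^\circ$. In the same way we find $r$ such indices with $|Dt_j|\le\eta$. Let $A'$ be the matrix of the corresponding vectors $O^ts_j/D$.

Both $A$ and $A'$ have a left inverse of Hilbert–Schmidt norm at most $\eta\sqrt r$. Since the two sets of indices are disjoint,

$$A'^{\,t}O^tA=0. \tag{5}$$

By Maurey's argument, every point of $\operatorname{conv}\{\pm g_i\}$ is within distance $1/\rho$ of an average of $\lceil\rho^2\rceil$ of the vectors $\pm g_i$. Thus $A=M+E$ with $M\in\mathcal N$ and $\|E\|_{HS}\le2\sqrt r$.

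Let $\sigma_1\ge\sigma_2\ge\dots$ denote singular values. The bound on the left inverse gives $\sigma_{3r/4}(A)\ge1/(2\eta)$, and we have $\sigma_{r/4+1}(E)\le4$. By Weyl's inequality,

$$\sigma_l(M)\ge\frac1{2\eta}-4\ge\frac1{4\eta}.$$

Therefore $U_M=MW$ with $\|W\|\le4\eta$, and

$$AW=U_M+F,\qquad\|F\|_{HS}\le8\eta\sqrt r.$$

Likewise $A'W'=U_{M'}+F'$ with $\|F'\|_{HS}\le8\eta\sqrt r$. By (5) we have $(U_{M'}+F')^tO^t(U_M+F)=0$. So the trace norm of $U_{M'}^tO^tU_M$ is at most

$$16\eta\sqrt{lr}+64\eta^2r\le20\eta r.$$

This matrix is a contraction, so its trace norm is at least the square of its Hilbert–Schmidt norm. By (4) we get $20\eta r\ge l^2/(4n)$, and hence $\eta\ge c$. ∎

By Lemma 5, the basis of a space $X$ as in Theorem 2 can be rescaled so that

$$\|v\|_1\le\|v\|_X\le n\|v\|_\infty. \tag{6}$$

We then put $h_j=\|e_j\|_X$, so that $1\le h_j\le n$. For a set $Z$ of coordinates, $X_Z$ is the span of the $e_j$ with $j\in Z$.

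**Lemma 9.** *Let $X$ satisfy (6), let $Z$ be a set of $s$ coordinates, and let $V:\ell_2^s\to Y$ and $S:Y\to\ell_2^s$. There is an isomorphism $W:X_Z\to\ell_2^s$ such that*

(i) *if $h_j\le h$ for all $j\in Z$, then $\|VW\|\|W^{-1}S\|\lesssim\|S\|\bigl(\ell(V)+\sqrt h\,\|V\|\bigr)$;*

(ii) *if $h_j\ge h$ for all $j\in Z$, then $\|VW\|\|W^{-1}S\|\lesssim\|V\|\bigl(\ell^*(S)+\sqrt{n/h}\,\|S\|\bigr)$.*

**Lemma 10.** *Let $Y$, $K$ and $u$ satisfy (1) and (2). Let $d$ be the number of indices with $b_i\le1$, and let $4\le\theta\le n^2$. There are nonnegative integers with $n_0+n_1+n_2+n_3=n$ and operators*

$$V_i:\ell_2^{n_i}\to Y,\qquad S_i:Y\to\ell_2^{n_i}\qquad(i=0,1,2,3)$$

*such that $(S_0,\dots,S_3)$ is the inverse of $[V_0,\dots,V_3]$ and the following hold.*

(i) *$\|S_i\|\lesssim\sqrt\theta$ for all $i$, and $\ell^*(S_i)\lesssim n^{1/4}\sqrt\theta$ for $i\le2$.*

(ii) *The columns of $V_0$ belong to $K$. For every $1\le s\le n_0$ there is a set $J$ of $s$ coordinates with $\|P_JS_0\|^2\lesssim(d+s\theta)/n_0$.*

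(iii) *$n_1\lesssim d/\theta$ and $\|V_1\|\lesssim\sqrt d/\theta$.*

(iv) *$\ell(V_2),\ell(V_3)\lesssim n^{3/4}/\sqrt\theta$, $\ \|V_2\|\lesssim\sqrt{n/\theta}$, $\ \|V_3\|\lesssim\sqrt n$, and $n_3\le n-d$.*

**Lemma 11.** *Let $m\le n^2$ and $4\le\theta\le n^2$, and let $\mathcal C\subset\sqrt\theta B$ be a compact subset of $\mathbb R^m$. Assume that*

$$|\det(x^j_i)_{i,j\in J}|\le1 \tag{7}$$

*for every $J\subset\{1,\dots,m\}$ and all $x^j\in\mathcal C$, $j\in J$. Then there is a matrix $H\succeq I$ with*

$$\|H\|\lesssim\theta,\qquad\sum_{j=1}^mH_{jj}^2\lesssim m,\qquad x^tH^{-1}x\lesssim1\quad(x\in\mathcal C).$$

**Proof of Lemma 11.** Let $\mathcal G_\lambda=\lambda\operatorname{conv}\{xx^t\mid x\in\mathcal C\}$. A matrix $\Gamma\in\mathcal G_\lambda$ has the form $\lambda\,\mathbb E\,xx^t$ for a random point $x$ of $\mathcal C$. A principal minor of $\Gamma$ of order $s$ equals $\lambda^s/s!$ times the expected square of a determinant as in (7), formed from $s$ independent copies of $x$. Hence

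$$\det(I+\Gamma_J)\le\sum_s\binom{|J|}s\frac{\lambda^s}{s!}\le\exp\bigl(2\sqrt{\lambda|J|}\bigr).$$

Put $N=\Gamma(I+\Gamma)^{-1}$. Since $((I+\Gamma)^{-1})_J\succeq(I+\Gamma_J)^{-1}$, we get

$$\sum_{j\in J}N_{jj}\le\operatorname{tr}\Gamma_J(I+\Gamma_J)^{-1}\le\log\det(I+\Gamma_J)\le2\sqrt{\lambda|J|}. \tag{8}$$

So the $j$-th term of the decreasing rearrangement of the diagonal of $N$ is at most $2\sqrt{\lambda/j}$, and

$$\sum_jN_{jj}^2\le4\lambda(1+\log m). \tag{9}$$

Let $t$ run through $1,2,4,\dots,t_*$, where $t_*$ is the largest power of $2$ not exceeding $\theta$. Put $\lambda_t=m/t^2$, and let $\Gamma_t$ maximize $\det(I+\Gamma)$ on $\mathcal G_{\lambda_t}$. For $x\in\mathcal C$ we differentiate along the segment from $\Gamma_t$ to $\lambda_txx^t$ and use (8). This gives

$$\lambda_t\,x^t(I+\Gamma_t)^{-1}x\le\operatorname{tr}\Gamma_t(I+\Gamma_t)^{-1}\le2\sqrt{\lambda_tm}.$$

Therefore we can write

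$$x=\Gamma_t^{1/2}q_t+r_t,\qquad|q_t|^2+|r_t|^2=x^t(I+\Gamma_t)^{-1}x\le2t.$$

Such a decomposition also holds for $t=2t_*$, with $\Gamma_t=0$, $q_t=0$ and $r_t=x$. Thus

$$x=r_1+\sum_{t\le t_*}(r_{2t}-r_t),\qquad r_{2t}-r_t=\Gamma_t^{1/2}q_t-\Gamma_{2t}^{1/2}q_{2t}.$$

Let $N_t=(\Gamma_t+\Gamma_{2t})(I+\Gamma_t+\Gamma_{2t})^{-1}$. Then

$$r_{2t}-r_t\in C\sqrt t\,\bigl(B\cap\mathcal E(\Gamma_t+\Gamma_{2t})\bigr)\subset C\sqrt2\,\mathcal E(tN_t).$$

We take $H=I+\sum_ttN_t$. The sum has $O(\log n)$ terms, so $x\in C\sqrt{\log n}\,\mathcal E(H)$. Also $\|H\|\le1+2\theta$.

Finally, $\Gamma_t+\Gamma_{2t}\in\mathcal G_\lambda$ for some $\lambda\le2m/t^2$. By (9), the diagonal of each $tN_t$ has Euclidean norm $\lesssim\sqrt m$. The same is then true for $H$. ∎

**Proof of Lemma 10.** Put $F=2u/\sqrt\theta$. Among all $m\ge0$ and all $n\times m$ matrices $A$ with columns $a_1,\dots,a_m\in K$ we maximize

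$$\Phi(A)=\theta^{-m}\,\frac{\det(AA^t+FF^t)}{\det(FF^t)}=\theta^{-m}\det(I+F^{-1}AA^tF^{-1}).$$

To see that this is possible, note that (1) and (2) give $\min b_i\ge1/n$. We split the coordinates according to whether $b_i\le1$ or $b_i>1$. By the inequalities of Fischer and Hadamard,

$$\Phi(A)\le\theta^{-m}(1+m\theta n^2)^d(1+\theta/4)^m\le2^{-m}(1+mn^4)^d.$$

So the maximum is attained. It is at least $1$, the value for $m=0$. Hence a maximizer satisfies

$$m\lesssim d. \tag{10}$$

Fix a maximizer. Let $L=[A,F]:\mathbb R^m\oplus\mathbb R^n\to\mathbb R^n$ and $M=(LL^t)^{-1}$. Then $\Pi=I-L^tML$ is the orthogonal projection onto $\ker L$. Neither adding a column $y\in K$ nor removing a column $a_j$ increases $\Phi$. Therefore

$$y^tMy\le\theta\quad(y\in K),\qquad\Pi_{jj}=1-a_j^tMa_j\le\frac1\theta\quad(j\le m). \tag{11}$$

For $y\in K$ put $x(y)=A^tMy$ and $q(y)=F^tMy$. Then

$$y=Ax(y)+Fq(y),\qquad|x(y)|^2+|q(y)|^2\le\theta. \tag{12}$$

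We check that $\mathcal C=x(K)$ satisfies (7). Let $y_j\in K$ for $j\in J$, and let $L'$ be obtained from $L$ by replacing $a_j$ with $\varepsilon_jy_j$, where $\varepsilon_j=\pm1$. By the Cauchy–Binet formula, the Cauchy–Schwarz inequality and maximality,

$$\det(L'L^tM)^2\le\frac{\det(L'L'^t)}{\det(LL^t)}\le1.$$

On the other hand,

$$\det(L'L^tM)=\det\bigl(\Pi_{ij}+\varepsilon_jx_i(y_j)\bigr)_{i,j\in J}.$$

This is affine in each $\varepsilon_j$, and the coefficient of $\prod\varepsilon_j$ is $\det(x_i(y_j))_{i,j\in J}$. Averaging against $\prod\varepsilon_j$ gives (7).

Let $P$ be the upper left $m\times m$ block of $\Pi$. Let $H$ be the sum of $\theta P$ and the matrix given by Lemma 11. By (11), $H$ still satisfies the conclusions of that lemma.

Next we remove some columns of $A$. Put $\kappa=C_0\log(m+n)$ and $p_j=\min(1,\kappa H_{jj}/\theta)$. Let $D$ be a random subset of $\{1,\dots,m\}$ that contains each $j$ independently with probability $p_j$. We apply Lemma 7 in $\mathbb R^{m+n}$ twice: to the vectors $H^{1/2}e_j$ with $\beta=\max(\theta,\|H\|)$, and to the vectors $\Pi e_j$, $j\le m$, with $\beta=1$. Together with Markov's inequality and (10), this gives a set $D$ such that

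$$|D|\le4\sum_jp_j\lesssim\frac d\theta,\qquad\sum_{j\in D}p_j\le4\sum_jp_j^2\lesssim\frac d{\theta^2}, \tag{13}$$

$$\sum_{j\in D}\frac{x_j(y)^2}{p_j}\lesssim\theta\qquad(y\in K), \tag{14}$$

$$\sum_{j\in D}\frac{z_j^2}{p_j}\ge\sum_{j\le m}z_j^2-\frac12|z|^2\qquad(z\in\ker L). \tag{15}$$

Let $I_0=\{1,\dots,m\}\setminus D$. Let $V_0$ have the columns $a_j$, $j\in I_0$, and let $G$ have the columns $\sqrt{p_j}\,a_j$, $j\in D$. By (13), $\|G:\ell_2\to Y\|\lesssim\sqrt d/\theta$. By (12) and (14), every $y\in K$ has a representation

$$y=V_0P_{I_0}x(y)+Gq_1+Fq_2,\qquad|q_1|^2+|q_2|^2\lesssim\theta. \tag{16}$$

Suppose now that $V_0w+Gq_1+Fq_2=0$, and write $q=(q_1,q_2)$. Define $\xi\in\mathbb R^m$ by $\xi_j=w_j$ on $I_0$ and $\xi_j=\sqrt{p_j}\,(q_1)_j$ on $D$. Then $z=(\xi,q_2)\in\ker L$, and (15) gives $|\xi|^2\le2|q_1|^2+|q_2|^2$. Thus $|z|\le\sqrt2|q|$. Since $z=\Pi z$, we also have $\xi\in|z|\,\mathcal E(P)$. We have shown that

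$$V_0w+Gq_1+Fq_2=0\quad\Longrightarrow\quad w\in\sqrt2\,|q|\,P_{I_0}\mathcal E(P). \tag{17}$$

In particular $|w|\le\sqrt2|q|$, and $V_0$ is injective.

We complete $V_0$ to an invertible operator. Let $\bar G$ and $\bar F$ be $G$ and $F$ followed by the quotient map onto $\mathbb R^n/\operatorname{Im}V_0$. Give the quotient the scalar product for which $\bar G\bar G^t+\bar F\bar F^t=I$. Let $E_1$ be the span of the eigenvectors of $\bar G\bar G^t$ with eigenvalue greater than $1/2$, and let $E_2=E_1^\perp$. Put $N_1=\bar G^tE_1$ and $N_2=\bar F^tE_2$.

The maps $\bar G:N_1\to E_1$ and $\bar F:N_2\to E_2$ are bijections whose inverses have norm at most $\sqrt2$. Hence $[V_0,G|_{N_1},F|_{N_2}]$ is invertible. Denote its inverse by $S=(S_0,S_1,S')$, and put $V_1=G|_{N_1}$. Then (iii) holds.

If $y=V_0w+Gq_1+Fq_2$, then $|(S_1y,S'y)|\le\sqrt2|q|$. Subtracting the two representations of $y$ and using (17), we get

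$$S_0y-w\in C|q|\,P_{I_0}\mathcal E(P). \tag{18}$$

Applied to (16), this gives $\|S:Y\to\ell_2\|\lesssim\sqrt\theta$. Applied to $y=Fq_2$, it gives $\|SF\|\le C$. Therefore, by (2),

$$\ell^*(S)\le C\ell^*(F^{-1})\lesssim n^{1/4}\sqrt\theta. \tag{19}$$

We prove (ii). Since $H\succeq\theta P$, it follows from (16) and (18) that

$$\|P_JS_0\|^2\lesssim\|H_J\|\qquad(J\subset I_0).$$

If $s\ge n_0/8$, any $J$ will do, because $\|H\|\lesssim\theta$. Otherwise we use $\operatorname{tr}H\lesssim d$, which shows that at least $n_0/2$ indices $j\in I_0$ satisfy $H_{jj}\lesssim d/n_0$. Select each of these independently with probability $p=8s/n_0$. By Chebyshev's inequality, at least $s$ are selected with probability at least $5/9$. Lemma 7 applies to the vectors $H^{1/2}e_j$ with some $\beta\lesssim\theta+d/(pn_0)$. So we obtain a set $J$ with $|J|\ge s$ and

$$\|H_J\|\le\tfrac32p\beta\lesssim\frac{s\theta+d}{n_0}.$$

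Passing to a subset of $J$ gives (ii).

It remains to split $N_2$. Let $\Sigma=I+AA^t$. By (1) and (10),

$$\mathcal E(\Sigma)\subset(\sqrt n+\sqrt m)K,\qquad\text{so}\qquad\|\Sigma^{1/2}:\ell_2^n\to Y\|\lesssim\sqrt n.$$

For $y\in K$ we have $FS'y=y-V_0S_0y-GS_1y$. The first term on the right lies in $B$, and the other two are images under $A$ of vectors of norm $\lesssim\sqrt\theta$. Thus

$$|\Sigma^{-1/2}FS'y|\lesssim\sqrt\theta\qquad(y\in K). \tag{20}$$

Choose an orthonormal basis $(f_i)$ of $N_2$ such that the vectors $\Sigma^{-1/2}Ff_i$ are orthogonal, and let $\tau_i$ be their lengths.

- For the indices with $\tau_i\le2/\sqrt\theta$, let $V_2$ have the columns $Ff_i$, and let $S_2y$ have the coordinates $\langle S'y,f_i\rangle$.
- For the other indices, let $V_3$ have the columns $Ff_i/\max(1,\tau_i)$, and let $S_3y$ have the coordinates $\max(1,\tau_i)\langle S'y,f_i\rangle$.

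Then (i) follows from the bound on $\|S\|$, (19) and (20). The bounds on $\ell(V_2)$ and $\ell(V_3)$ follow from (2). The bounds on $\|V_2\|$ and $\|V_3\|$ follow from $\|\Sigma^{-1/2}V_2\|\le2/\sqrt\theta$ and $\|\Sigma^{-1/2}V_3\|\le1$.

Finally, let $f\ne0$ lie in the span of the $f_i$ with $\tau_i>2/\sqrt\theta$. Then $|Ff|\ge|\Sigma^{-1/2}Ff|>2|f|/\sqrt\theta$, that is, $|uf|>|f|$. So this span meets the span of the $e_i$ with $b_i\le1$ only in $0$. Hence $n_3\le n-d$. ∎

**Proof of Lemma 9.** Apply Lemma 5 to $X_Z$, and let $\Delta$ be the diagonal matrix with entries $\sqrt{z_jh_j}$. We have $h_j|v_j|\le\|v\|$ and $|\zeta_j|/h_j\le\|\zeta\|_*$. Therefore

$$|\Delta v|^2=\sum z_j|v_j|\cdot h_j|v_j|\le\|v\|^2,\qquad 
|\Delta^{-1}\zeta|^2=s\sum x_j|\zeta_j|\cdot\frac{|\zeta_j|}{h_j}\le s\|\zeta\|_*^2.$$

This means that $\|\Delta:X_Z\to\ell_2^s\|\le1$ and $\|\Delta^{-1}:\ell_2^s\to X_Z\|\le\sqrt s$. We take $W=O\Delta$ with a suitable $O\in O(s)$.

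By (6), the vector $\mathbf 1$ with all coordinates equal to $1$ satisfies $\|\mathbf 1\|_*\le1$ and $\|\mathbf 1\|\le n$. We also use $\mathbb E\max_j|g_j|\le C\sqrt{\log n}$.

(i) Since $\sqrt{z_j}\le(z_j+1)/2$, we have $\ell^*(\Delta)\lesssim\sqrt h$. By Lemma 6 there is $O$ with

$$\|VO\Delta\|\lesssim s^{-1/2}\bigl(\ell(V)+\sqrt h\,\|V\|\bigr).$$

For every $O$ we have $\|\Delta^{-1}O^tS\|\le\sqrt s\,\|S\|$.

(ii) The entries of $\Delta^{-1}$ are $\sqrt{sx_j/h_j}$, and $\sqrt{x_j}\le(\sqrt n\,x_j+1/\sqrt n)/2$. So $\ell(\Delta^{-1})\lesssim\sqrt{sn/h}$. By Lemma 6 there is $O$ with

$$\|\Delta^{-1}O^tS\|\lesssim\sqrt{n/h}\,\|S\|+\ell^*(S).$$

For every $O$ we have $\|VO\Delta\|\le\|V\|$. ∎

**Proof of Theorem 2.** Let $X$ satisfy (6), and let $Y$ and $u$ satisfy (1) and (2). The norm $n\|\cdot\|_{X^*}$ satisfies (6), with $n/h_j$ in place of $h_j$. The norm $\sqrt n\|\cdot\|_{Y^*}$ satisfies (1) and (2), with $u^{-1}$ in place of $u$. Moreover,

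$$\#\{h_j>\sqrt n\}+\#\{h_j<\sqrt n\}\le n\le\#\{b_i\le1\}+\#\{b_i\ge1\}.$$

Since $d(X,Y)=d(X^*,Y^*)$, we may therefore assume that

$$\#\{j\mid h_j>\sqrt n\}\le d, \tag{21}$$

where $d=\#\{i\mid b_i\le1\}$.

Arrange the coordinates so that $h_1\ge\dots\ge h_n$. Let $k$ be the largest index with $h_k\ge k/\sqrt n$. Then

$$h_j\ge\frac k{\sqrt n}\quad(j\le k),\qquad h_j\le\frac{2k}{\sqrt n}\quad(j>k). \tag{22}$$

Choose $\Lambda$ with $1\le\Lambda\lesssim1$ such that Lemma 10(iii) gives $n_1\le\Lambda d/\theta$ for every admissible $\theta$. We apply Lemma 10 with

$$\theta=4\Lambda\max(1,d/k).$$

Then $n_1\le k$, $d/\theta\le k$ and $k\theta\lesssim n$.

Let $s=\min\bigl(n_0,\max(0,k-n_1-n_2)\bigr)$. There is a set $J$ of $s$ columns of $V_0$ such that

$$\|P_JS_0\|\lesssim1. \tag{23}$$

For $s=0$ there is nothing to prove. If $d\le2k$, then $\theta\lesssim1$ and any $J$ will do. If $s>0$ and $d>2k$, then $n_1+n_2<k$ and $n_0+n_1+n_2=n-n_3\ge d$, so $n_0\ge d/2$. Since $s\theta\le k\theta\lesssim d$, we get (23) from Lemma 10(ii).

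Divide $\{1,\dots,n\}$ into five consecutive intervals $Z_1,Z_2,Z_J,Z_3,Z_0$, in this order, of lengths $n_1,\ n_2,\ s,\ n_3,\ n_0-s$. We claim that

$$h_j\theta\lesssim\sqrt n\qquad(j\in Z_3\cup Z_0). \tag{24}$$

If $n_1+n_2+s\ge k$, this follows from (22) and $k\theta\lesssim n$. Otherwise $s=n_0$, so $k>n_0+n_1+n_2\ge d$. In this case $\theta\lesssim1$, and every $j\in Z_3\cup Z_0$ exceeds $d$. So $h_j\le\sqrt n$ by (21), and (24) follows.

We now match each interval with a block $(V,S)$ of the decomposition of $Y$, by an isomorphism $W$. We call $\|VW\|\|W^{-1}S\|$ the cost of the match. Empty blocks are omitted.

The interval $Z_1$ is matched with $(V_1,S_1)$. It is contained in $\{1,\dots,k\}$. By (22) and Lemma 9(ii), the cost is

$$\lesssim\frac{\sqrt d}\theta\Bigl(n^{1/4}\sqrt\theta+\frac{n^{3/4}}{\sqrt k}\sqrt\theta\Bigr)\lesssim n^{3/4}.$$

The interval $Z_2$ is split into the indices with $h_j>\sqrt n$ and those with $h_j\le\sqrt n$. We split the columns of $V_2$ and the rows of $S_2$ accordingly. By Lemma 9(ii) and 9(i), respectively, the two costs are

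$$\lesssim\sqrt{n/\theta}\;n^{1/4}\sqrt\theta=n^{3/4}\qquad\text{and}\qquad\lesssim\sqrt\theta\Bigl(\frac{n^{3/4}}{\sqrt\theta}+n^{1/4}\sqrt{n/\theta}\Bigr)=2n^{3/4}.$$

The interval $Z_J$ is matched with the columns of $V_0$ in $J$ and with $P_JS_0$. It is contained in $\{1,\dots,k\}$. The columns belong to $K$, so they define an operator on $\ell_2^s$ of norm at most $\sqrt k$. By (23), Lemma 10(i) and Lemma 9(ii), the cost is

$$\lesssim\sqrt k\Bigl(n^{1/4}\sqrt\theta+\frac{n^{3/4}}{\sqrt k}\Bigr)\lesssim n^{3/4}.$$

The interval $Z_3$ is matched with $(V_3,S_3)$. Let $h$ be the largest $h_j$ with $j\in Z_3\cup Z_0$. By Lemma 9(i) and (24), the cost is

$$\lesssim\sqrt\theta\Bigl(\frac{n^{3/4}}{\sqrt\theta}+\sqrt{hn}\Bigr)\lesssim n^{3/4}.$$

The interval $Z_0$ is matched with the remaining columns of $V_0$, and here $W$ is the identity. By (6) we have $\|VW\|\le1$. For $\zeta$ in the unit ball of $X_{Z_0}^*$ we have $|\zeta|^2\le\|\zeta\|_1\|\zeta\|_\infty\le nh$. Hence $\|W^{-1}:\ell_2\to X_{Z_0}\|\le\sqrt{nh}$. By (24), the cost is $\lesssim\sqrt{nh\theta}\lesssim n^{3/4}$.

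We have obtained at most six blocks $(Z^b,V^b,S^b,W^b)$, each of cost $\lesssim n^{3/4}$. Multiplying $W^b$ by a scalar, we may assume that $\|V^bW^b\|=1$. The operator

$$T=\sum_bV^bW^bP_{Z^b}:X\to Y$$

has the inverse $\sum_b(W^b)^{-1}S^b$. Thus $\|T\|\le6$ and $\|T^{-1}\|\lesssim n^{3/4}$. ∎

&nbsp;
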